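\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remar}[prop]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Lbar}{\overline{\Lambda}}
\newcommand{\rhobar}{\overline{\rho}}

\title{A Katz--Gabber theorem for number fields}
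\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
For an odd prime $p$ we show that every Galois extension of a $p$-adic local field with virtually pro-$p$ Galois group, in particular every $p$-adic Lie extension, is the completion of an extension of a number field which is unramified outside $p$ and has the same Galois group. We deduce that local Galois deformation rings, for an arbitrary target group, are retracts of global ones.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
Let $K$ be a local field with absolute Galois group $\Gamma_K$. If $K=k(\!(t)\!)$ then a theorem of Katz and Gabber \cite{katz}, which extends work of Harbater \cite{harbater}, says that the map from $\Gamma_K$ to the fundamental group of $\mathbb G_{m,k}$ has a retraction. So a representation of $\Gamma_K$ with values in any group extends to a global representation with the same image and with controlled ramification, and the extension is compatible with all operations on representations. This is a basic tool for proving local statements by global means.

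Suppose now that $K$ is a finite extension of $\Qp$, and let $\rho:\Gamma_K\rightarrow H$ be a continuous surjection onto a profinite group. The analogous problem is to find a number field $F$, a place $v$ with $F_v=K$, and a finitely ramified homomorphism $\Gamma_F\rightarrow H$ which extends $\rho$. For finite $H$ this follows from Krasner's lemma; see \cite{MB} for a much finer statement, and \cite[Section 6]{kumar} for a discussion of the analogy with \cite{katz}. For infinite $H$ two restrictions are unavoidable. One cannot prescribe $F$, since $\Gamma_{\Qp}$ surjects onto $\Zp^2$ and $\Gamma_{\QQ}$ does not. One cannot allow every $H$ either, since no number field has a finitely ramified $\widehat{\mathbb Z}$-extension. The groups that matter in the theory of $p$-adic representations and their families are \textit{virtually pro-$p$}, which means that they have an open pro-$p$ subgroup.

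In this paper we solve the problem for all such groups, when $p$ is odd.

\begin{thm}[Theorem \ref{main}]\label{intro_main}
Let $p$ be an odd prime, let $K$ be a finite extension of $\Qp$ and let $\rho:\Gamma_K\rightarrow H$ be a continuous homomorphism to a virtually pro-$p$ profinite group. Then there exist a number field $F$, a place $v$ of $F$ with $F_v=K$ and a continuous homomorphism $\phi:\Gamma_F\rightarrow H$ such that:
\begin{enumerate}
\item (ramification) $\phi$ is unramified outside $p$;
\item (extension) the restriction of $\phi$ to the decomposition group at $v$ is equal to $\rho$, and $\phi$ has the same image as $\rho$.
\end{enumerate}
\end{thm}

The strongest case is $H=\Gal(L(p)/K)$, where $L/K$ is finite Galois and $L(p)$ is the maximal pro-$p$ extension of $L$. The theorem then says that this group is a retract of a global Galois group with restricted ramification. We do not treat $p=2$, see Remark \ref{two}, and we give no bound on the degree of $F$.

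Let us compare the theorem with earlier work. Results of Kuz'min (see \cite[Chapter X]{NSW}), of Chenevier \cite{che} and of Chenevier--Clozel \cite{CC} show that local Galois groups, or their maximal pro-$p$ quotients, \textit{embed} into Galois groups with restricted ramification. These results do not provide a retraction. Wingberg's free product decompositions (see again \cite[Chapter X]{NSW}) do provide one in the pro-$p$ setting, but they require the vanishing of a Selmer group, and we do not know how to achieve this for a field with a given completion. The method of Ramakrishna \cite{ram}, \cite{FKP} kills the obstructions to lifting a representation into a reductive group by allowing tame ramification at auxiliary primes. It is of no use for a general target, because a homomorphism from $\Gamma_F$ to a free pro-$p$ group, or to a torsion-free nilpotent pro-$p$ group, is automatically unramified outside $p$. Already for the Heisenberg group over $\Zp$ the obstruction lies in a group whose finiteness is Leopoldt's conjecture. Our argument is unconditional, and at no point do we make the obstruction groups vanish.

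\subsection{Strategy of the proof}
We may assume that $\rho$ is surjective. Let $N$ be an open normal pro-$p$ subgroup of $H$, let $\Delta=H/N$ and let $\Lambda=\Fp[\Delta]$. Class field theory for a suitable CM field extends $\rho$ modulo the commutator subgroup of $N$. It remains to climb the lower central series of $N$, keeping the restrictions to a set $T$ of places above $p$ fixed. The obstructions lie in relative cohomology groups $H^2_T(F,-)$. There are infinitely many of them, so they cannot be killed one at a time by enlarging $F$.

Instead we use cup products. A non-zero linear form $\xi$ on $H^2_T(F,\Lambda\otimes\Lambda)$ defines a bilinear form $\xi(x\cup y)$ on $H^1_T(F,\Lambda)$. Let $\rk_T(F)$ be the smallest rank of these bilinear forms.

\begin{thm}[Theorem \ref{criterion}]\label{intro_criterion}
Suppose that $N$ is generated by $d\ge 1$ elements and that the local homomorphisms at the places in $T$ have been extended modulo the commutator subgroup of $N$. If
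$$\rk_T(F)\ge 2(d^2+1)\dim H^2_T(F,\Lambda)+2$$
then, up to conjugation, they extend to a homomorphism $\Gamma_F\rightarrow H$ unramified outside $p$.
\end{thm}

Indeed, the first obstruction is a system of quadratic equations. Under the hypothesis the bad locus has such large codimension that there is a solution outside it. At such a solution every later obstruction can be removed by changing the lift one level further up. The idea of correcting an earlier level goes back to Hamblen--Ramakrishna \cite{HR} and is developed in \cite{FKP}.

We then construct a field satisfying the hypothesis in two steps. First we build a tower of degree $p^n$ in which the obstruction groups have dimension $O(n)$. Controlling class groups in a tower of well-chosen cyclic extensions of degree $p$ is an idea of Ozaki \cite{ozaki}, see also \cite{HMR}. Then we make one more cyclic extension $F'$, ramified at $n^2$ primes. Characters $y$ ramified at these primes become unramified over $F'$, and the projection formula computes the cup product of an unramified class $x'$ over $F'$ with $y$ as $\cores(x')\cup y$. We can prescribe this product, and we obtain $\rk_T(F')\ge n^2/p-O(n)$. Both steps rest on Proposition \ref{key}, which governs a triple product by a Frobenius element in a Heisenberg extension. This is in the tradition of the R\'edei symbol and of the governing fields in \cite{smith}.

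\subsection{Application}
Let $G$ be an affine group scheme of finite type over the ring of integers of a finite extension of $\Qp$ with residue field $k$, and let $\rhobar:\Gamma_K\rightarrow G(k)$ be a continuous representation. We show in Corollary \ref{defrings} that, for a suitable $F$, the universal framed deformation of $\rhobar$ extends to a representation of $\Gamma_F$ which is unramified outside $p$. There is no hypothesis on $\rhobar$, and $G$ need not be reductive. As in \cite{katz}, the extension is given by an exact tensor functor.

\subsection{Overview by section}
Section \ref{sec_free} contains two lemmas on free modules. In Section \ref{sec_coh} we recall Poitou--Tate duality in the form that we need. Theorem \ref{intro_criterion} is proved in Section \ref{sec_crit}. In Section \ref{sec_aux} we construct the auxiliary primes. In Section \ref{sec_field} we construct the number field and prove Theorem \ref{intro_main}. The consequences are collected in Section \ref{sec_app}.

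\subsection{Notation}
Throughout $p$ is odd and $K$ is a finite extension of $\Qp$ inside $\overline{\QQ}_p$. All number fields are subfields of $\overline{\QQ}\subset\overline{\QQ}_p$, so each of them has a distinguished place $v$. If $F$ is a dense subfield of $K$ then $\Gamma_K\subset\Gamma_F$ is a decomposition group at $v$. For every other finite place $u$ we choose a decomposition group $\Gamma_u\subset \Gamma_F$. We write $S$ for the set of places above $p$, and $\Gamma_{F,R}$ for the Galois group of the maximal extension of $F$ unramified outside $R$. A set of places of $F$ and the set of places above it in an extension of $F$ are denoted by the same letter. Cochains are continuous, dimensions are taken over $\Fp$, and $M^D=\Hom(M,\mu_p)$. We regard the invariant map $\inv_u$ on $H^2(F_u,\mu_p)$ as taking values in $\Fp$.

We fix a surjection $\rho:\Gamma_K\rightarrow H$ and an open normal pro-$p$ subgroup $N$ of $H$. We let $\Delta=H/N=\Gal(L/K)$ and $\Lambda=\Fp[\Delta]$. The group $N$ is a pro-$p$ quotient of $\Gamma_L$, so it is topologically generated by some number $d\ge 1$ of elements. We put $[g,h]=ghg^{-1}h^{-1}$, denote by $N=N_1\supset N_2\supset\cdots$ the closed lower central series, and let $A_i=N_i/N_{i+1}$. These are finitely generated $\Zp[\Delta]$-modules.

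\section{Free submodules}\label{sec_free}
The order of $\Delta$ may be divisible by $p$, so a large $\Lambda$-module need not contain a free one. The lemmas in this section deal with this point. They are used only in Proposition \ref{large_rank}.

\begin{lem}\label{free1}
Let $P$ be a free right module of rank $e$ over a finite $\Fp$-algebra and let $P'$ be a submodule.
\begin{enumerate}
\item If $\dim P/P'\le t$ then $P'$ contains a free module of rank at least $e-t$.
\item If $\dim P'\le t$ then $P/P'$ contains a free module of rank at least $e-t$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix a basis of $P$. In (1) some set of at most $t$ basis vectors generates $P/P'$. By subtracting a linear combination of these from each of the other basis vectors we obtain linearly independent elements of $P'$. In (2) some set of at most $t$ coordinate functions is jointly injective on $P'$. The basis vectors corresponding to the other coordinates span a submodule which meets $P'$ trivially.
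\end{proof}

Let $\Lbar$ be the quotient of $\Lambda$ by its Jacobson radical. If $\mathcal H$ is an additive functor on left $\Lambda$-modules then right multiplication makes $\mathcal H(\Lambda)$ and $\mathcal H(\Lbar)$ into right modules over $\Lambda$ and $\Lbar$.

\begin{lem}\label{free2}
Let $\mathcal H$ be a left exact functor from finite $\Lambda$-modules to finite dimensional $\Fp$-vector spaces, and let $e$ and $t$ be integers. Assume that $\dim\mathcal H(M)\ge e\dim M$ for all $M$, and that the cokernel of $\mathcal H(\Lambda)\rightarrow\mathcal H(\Lbar)$ has dimension at most $t$. Then $\mathcal H(\Lambda)$ contains a free $\Lambda$-module of rank at least $e-t$.
\end{lem}
\begin{proof}
The first assumption, applied to the simple factors of $\Lbar$, shows that $\mathcal H(\Lbar)$ contains a free $\Lbar$-module of rank $e$. By Lemma \ref{free1} there are at least $e-t$ elements $x_i\in\mathcal H(\Lambda)$ whose images in $\mathcal H(\Lbar)$ are linearly independent over $\Lbar$.

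Since $\Lambda$ is a Frobenius algebra, its left and right socles agree and are isomorphic to $\Lbar$ as left modules. So the socle is equal to $\Lambda s$, where right multiplication by $s$ factors as $\Lambda\twoheadrightarrow\Lbar\hookrightarrow\Lambda$. If there is a non-trivial relation between the $x_i$ then there is one of the form $\sum_i x_i\lambda_i s=0$. As $\mathcal H$ is left exact, the image of $\sum_i x_i\lambda_i$ in $\mathcal H(\Lbar)$ is zero. Hence every $\lambda_i$ lies in the radical and $\lambda_i s=0$, a contradiction.
\end{proof}

\section{Relative Galois cohomology}\label{sec_coh}
Let $F$ be a totally imaginary number field, let $R\supset S$ be a finite set of finite places and let $\Sigma\subset R$. Let $M$ be a finitely generated $\Zp$-module with a continuous action of $\Gamma_{F,R}$. A \textit{relative $i$-cochain} is a tuple $(c,(b_u)_{u\in\Sigma})$ with $c\in C^i(\Gamma_{F,R},M)$ and $b_u\in C^{i-1}(\Gamma_u,M)$. Its differential is $(dc,(c|_{\Gamma_u}-db_u)_u)$. We denote the cohomology groups by $H^i_\Sigma(F,R,M)$, and we omit $R$ if $R=S$. They are finitely generated $\Zp$-modules, and $H^i_\emptyset$ is the usual cohomology. For $T\subset\Sigma$ there is an exact sequence
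\begin{equation}\label{les}
\cdots\rightarrow H^i_\Sigma(F,R,M)\rightarrow H^i_T(F,R,M)\rightarrow\bigoplus_{u\in\Sigma\setminus T}H^i(F_u,M)\rightarrow\cdots.
\end{equation}
Shapiro's lemma holds for these groups, and they have restriction and corestriction maps.

If $x=(x,(a_u))$ is a relative $1$-cocycle and $y$ is an ordinary $1$-cocycle then their cup product is the relative $2$-cocycle
\begin{equation}\label{cup}
x\cup y=(x\cup y,(a_u\cup y)_u).
\end{equation}
It satisfies the projection formula. We use the same definition if $y=(y,(a'_u))$ is also a relative cocycle. In that case \eqref{cup} is cohomologous to $(x\cup y,(-x\cup a'_u)_u)$, because the local components differ by $d(a_u\cup a'_u)$.

\begin{prop}[Poitou--Tate]\label{PT}
Assume that $\Sigma$ is neither empty nor equal to $R$.
\begin{enumerate}
\item $H^i_\Sigma(F,R,M)=0$ for $i\neq 1,2$. Thus $H^1_\Sigma$ is left exact and $H^2_\Sigma$ is right exact.
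\item If $pM=0$ then there is a perfect pairing
$$\langle\ ,\ \rangle: H^1_{R\setminus\Sigma}(F,R,M^D)\times H^2_\Sigma(F,R,M)\rightarrow\Fp,$$
under which restriction and corestriction are adjoint.
\item If $pM=0$ then
$$\dim H^1_\Sigma(F,R,M)-\dim H^2_\Sigma(F,R,M)=\Bigl(\tfrac12[F:\QQ]-\sum_{u\in\Sigma\cap S}[F_u:\Qp]\Bigr)\dim M.$$
\end{enumerate}
\end{prop}
\begin{proof}
If $pM=0$ then cup product into $H^3_R(F,R,\mu_p)=\Fp$ puts $H^i_\Sigma(F,R,M)$ and $H^{3-i}_{R\setminus\Sigma}(F,R,M^D)$ in perfect duality for every $i$, see \cite[Chapters 5 and 6]{nekovar}. The groups $H^0_\Sigma$ and $H^0_{R\setminus\Sigma}$ vanish, as both sets are non-empty. This gives (2), and (1) when $pM=0$. The general case of (1) follows by d\'evissage and passage to the limit. Part (3) follows from \eqref{les} and the local and global Euler characteristic formulas \cite[(7.3.1), (8.7.4)]{NSW}.
\end{proof}

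We will need a formula for the pairing. Let $(\chi,(m_u)_{u\in R\setminus\Sigma})$ and $(c,(b_u)_{u\in\Sigma})$ be relative cocycles of degrees $1$ and $2$. Choose $\eta\in C^2(\Gamma_F,\mu_p)$ with $d\eta=\chi\cup c$. Let $\eta_u=m_u\cup c$ for $u\in R\setminus\Sigma$ and let $\eta_u=-\chi\cup b_u$ for $u\in\Sigma$. For $u\notin R$ let $\eta_u$ be any unramified cochain on $\Gamma_u$ with $d\eta_u=\chi\cup c$. The choice does not matter, because $H^2(\widehat{\mathbb Z},\mu_p)=0$. Then
\begin{equation}\label{formula}
\langle\chi,c\rangle=\sum_u\inv_u(\eta_u-\eta),
\end{equation}
where $u$ runs over all finite places. Indeed, the sum is independent of $\eta$ by the reciprocity law. Since $H^3(\Gamma_{F,R},\mu_p)=0$, we may choose $\eta$ on $\Gamma_{F,R}$. Then the terms with $u\notin R$ vanish and \eqref{formula} is the definition of the pairing, up to a choice of sign.

\begin{defi}
Suppose that a homomorphism $\Gamma_{F,S}\rightarrow\Delta$ is given and that $\emptyset\neq\Sigma\subsetneq S$. We let $\rk_\Sigma(F)$ be the minimum, taken over all non-zero linear forms $\xi$ on $H^2_\Sigma(F,\Lambda\otimes\Lambda)$, of the rank of the bilinear form $\xi(x\cup y)$ on $H^1_\Sigma(F,\Lambda)$. If there is no such $\xi$ then we let $\rk_\Sigma(F)=\infty$.
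\end{defi}

\begin{lem}\label{shrink}
Let $\emptyset\ne T\subset\Sigma\subsetneq S$, let $h=\dim H^2_\Sigma(F,\Lambda)$ and assume that $[F_u:\Qp]\ge f$ for all $u\in\Sigma\setminus T$. Then
$$\dim H^2_T(F,\Lambda)\le h+|\Delta|\cdot|\Sigma\setminus T|,\qquad \rk_T(F)\ge\min\bigl(\rk_\Sigma(F),\,f-2|\Delta|-2h\bigr).$$
\end{lem}
\begin{proof}
The first bound follows from \eqref{les} and local duality. Let $\xi$ be a non-zero linear form on $H^2_T(F,\Lambda\otimes\Lambda)$. If its pullback to $H^2_\Sigma(F,\Lambda\otimes\Lambda)$ is non-zero then the associated bilinear form has rank at least $\rk_\Sigma(F)$.

Otherwise \eqref{les} shows that $\xi$ is a sum of linear forms $\xi_u$ on $H^2(F_u,\Lambda\otimes\Lambda)$, for $u\in\Sigma\setminus T$, which are not all zero. By local duality $\xi_u$ corresponds to a $\Gamma_u$-equivariant map $\alpha_u:\Lambda\rightarrow\Lambda^D$, and the rank of $\xi_u(x\cup y)$ on $H^1(F_u,\Lambda)$ is the rank of $H^1(\alpha_u)$. Suppose that the image $W$ of $\alpha_u$ is non-zero. Then $\dim H^1(F_u,W)\ge f$. The cokernel of $H^1(F_u,\Lambda)\rightarrow H^1(F_u,W)$ and the kernel of $H^1(F_u,W)\rightarrow H^1(F_u,\Lambda^D)$ both have dimension at most $|\Delta|$. So the form $\sum_u\xi_u(x\cup y)$ on $\bigoplus_{u\in\Sigma\setminus T}H^1(F_u,\Lambda)$ has rank at least $f-2|\Delta|$. The image of $H^1_T(F,\Lambda)$ in this space has codimension at most $h$ by \eqref{les}, so restricting to it lowers the rank by at most $2h$.
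\end{proof}

\section{A lifting criterion}\label{sec_crit}
In this section $F$ is totally imaginary, $\Gamma=\Gamma_{F,S}$ and $\emptyset\neq T\subsetneq S$. We are given a homomorphism $\phi_1:\Gamma\rightarrow H/N_2$ and, for every $u\in T$, a homomorphism $\rho_u:\Gamma_u\rightarrow H$ which lifts $\phi_1|_{\Gamma_u}$. We write $H^i_T(M)$ for $H^i_T(F,M)$ and let $t=\dim H^2_T(\Lambda)$. Our goal is the following result.

\begin{thm}\label{criterion}
If $\rk_T(F)\ge 2(d^2+1)t+2$ then there is a continuous homomorphism $\phi:\Gamma\rightarrow H$ such that $\phi|_{\Gamma_u}$ is conjugate to $\rho_u$ for every $u\in T$.
\end{thm}

We first pass from $\Lambda$ to arbitrary coefficients.

\begin{lem}\label{coeff}
Let $M_1\otimes_{\Zp}M_2\rightarrow M_3$ be a surjection, where the $M_i$ are finitely generated $\Zp[\Delta]$-modules, and let $\xi:H^2_T(M_3)\rightarrow\Fp$ be a non-zero homomorphism. Then the pairing $\xi(x\cup y)$ on $H^1_T(M_1)\times H^1_T(M_2)$ has rank at least $\rk_T(F)-2t$.
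\end{lem}
\begin{proof}
Write $M_1$ and $M_2$ as quotients of free modules. As $H^2_T$ is right exact, there are maps $\Zp[\Delta]\rightarrow M_i$ such that the pullback of $\xi$ to
$$H^2_T(\Zp[\Delta]\otimes\Zp[\Delta])/p=H^2_T(\Lambda\otimes\Lambda)$$
is non-zero. The cokernel of $H^1_T(\Zp[\Delta])\rightarrow H^1_T(\Lambda)$ is the $p$-torsion of $H^2_T(\Zp[\Delta])$. Its dimension is at most $\dim H^2_T(\Zp[\Delta])/p=t$, and the assertion follows.
\end{proof}

\subsection{Obstructions}
Let $J\subset N$ be a closed normal subgroup of $H$. A \textit{solution modulo $J$} is a tuple $(\phi,(g_u)_{u\in T})$, where $\phi:\Gamma\rightarrow H/J$ is a continuous homomorphism congruent to $\phi_1$ modulo $N$, and the $g_u\in N/J$ satisfy $\phi|_{\Gamma_u}=g_u\rho_ug_u^{-1}$ in $H/J$.

Let $J'\subset J$ be a closed normal subgroup of $H$ such that $J/J'$ is abelian and topologically finitely generated. Choose a continuous map $\tilde\phi:\Gamma\rightarrow H/J'$ lifting $\phi$, and lifts $\tilde g_u$ of $g_u$. Then
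\begin{equation}\label{obs}
c(g,h)=\tilde\phi(g)\tilde\phi(h)\tilde\phi(gh)^{-1},\qquad b_u(g)=\tilde\phi(g)\bigl(\tilde g_u\rho_u(g)\tilde g_u^{-1}\bigr)^{-1}
\end{equation}
is a relative $2$-cocycle with values in $J/J'$. Changing the lifts changes it by an arbitrary relative coboundary. Hence its class in $H^2_T(J/J')$ vanishes if and only if the solution lifts to a solution modulo $J'$. The class is compatible with enlarging $J'$.

A relative $1$-cocycle $z=(z,(a_u))$ with values in $A_1$ defines a solution $(z\phi_1,(a_u^{-1}))$ modulo $N_2$. Let $o(z)\in H^2_T(A_2)$ be the obstruction to lifting it modulo $N_3$. We write $[z\cup z']$ for the cup product with respect to the commutator map $A_1\otimes A_1\twoheadrightarrow A_2$. The next lemma is a relative version of a formula of Zarhin \cite{zarhin}.

\begin{lem}\label{quadratic}
$o(z+z')-o(z)-o(z')+o(0)=[z\cup z']$.
\end{lem}
\begin{proof}
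Since $A_2$ is central in $N/N_3$, the group $\Gamma$ acts on $N/N_3$ via $\phi_1$. Choose lifts $\tilde z$ and $\tilde a_u$ with values in $N/N_3$, and compute \eqref{obs} using $\tilde z\tilde\phi_1$ and $\tilde a_u^{-1}$. We find that $o(z)-o(0)$ is represented by the cochains
$$(g,h)\mapsto\tilde z(g)\cdot{}^g\tilde z(h)\cdot\tilde z(gh)^{-1},\qquad g\mapsto\tilde z(g)\cdot{}^g\tilde a_u^{-1}\cdot\tilde a_u.$$
For $z+z'$ we use the lifts $\tilde z'\tilde z$ and $\tilde a'_u\tilde a_u$. The first cochain for $z+z'$ is then the product of those for $z$ and $z'$ and of $[z(g),{}^gz'(h)]$. The second is the product of those for $z$ and $z'$ and of $w\tilde a_u^{-1}w^{-1}\tilde a_u$, where $w=(\tilde a'_u)^{-1}\cdot{}^g\tilde a'_u$. As $w$ lifts $z'(g)$, this element is $[a_u,z'(g)]$. We obtain the cocycle \eqref{cup}.
\end{proof}

Let $\Omega=\Zp[\![H]\!]$ and let $I$ be the kernel of $\Omega\rightarrow\Zp[\Delta]$. The map $n\otimes h\mapsto(n-1)h$ identifies $A_1\otimes\Zp[\Delta]$ with $I/I^2$. So we have an exact sequence of $H/N_2$-modules
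\begin{equation}\label{universal}
0\rightarrow A_1\otimes\Zp[\Delta]\rightarrow\Omega/I^2\rightarrow\Zp[\Delta]\rightarrow 0.
\end{equation}
If we let $\Gamma$ act via $z\phi_1$ then the outer terms do not depend on $z$, and we get a connecting homomorphism
$$\partial_z:H^1_T(\Zp[\Delta])\rightarrow H^2_T(A_1\otimes\Zp[\Delta]).$$
For $\omega\in\Omega/I^2$ with image $\bar\omega\in\Zp[\Delta]$ we have $z(g)\phi_1(g)\omega=\phi_1(g)\omega+z(g)\otimes g\bar\omega$. By the remark following \eqref{cup} this gives
\begin{equation}\label{affine}
\partial_z(y)=\partial_0(y)+z\cup y.
\end{equation}

\subsection{Proof of the criterion}
We now assume that $\rk_T(F)\ge 2(d^2+1)t+2$.

\begin{prop}\label{good_z}
There is a relative $1$-cocycle $z$ such that $o(z)=0$ and $\partial_z$ is surjective.
\end{prop}
\begin{proof}
Let $s=d^2t$ and $r=2s+2$. The $\Zp[\Delta]$-modules $A_1\otimes\Zp[\Delta]$ and $A_2$ are generated by at most $d^2$ elements. Hence the $\Zp$-modules $O_1=H^2_T(A_1\otimes\Zp[\Delta])$ and $O_2=H^2_T(A_2)$ are generated by at most $s$ elements. By Lemma \ref{coeff} every non-zero homomorphism $\xi$ from $O_1$ or $O_2$ to $\Fp$ gives a pairing of rank at least $r$.

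Choose $m$ cocycles whose classes generate $H^1_T(A_1)$, and use them to regard $o(z)$ and $\partial_z$ as functions of $z\in\Zp^m$. By Lemma \ref{quadratic} we have
$$o(z)=o(0)+\ell(z)+\tfrac12[z\cup z],$$
where $\ell$ is additive and therefore $\Zp$-linear. Thus $o$ induces a polynomial map $\bar o:\Fp^m\rightarrow O_2/p$. We estimate the densities of three subsets of $\Fp^m$.

For every non-zero $\xi:O_2\rightarrow\Fp$ the quadratic part of $\xi\circ\bar o$ has rank at least $r$. So the mean value of $\exp(2\pi i\,\xi(\bar o(z))/p)$ has absolute value at most $p^{-r/2}$. By summing over $\xi$ we see that the zero set of $\bar o$ has density at least $p^{-s}-p^{-r/2}$.

If the derivative of $\bar o$ at $z$ is not surjective then it is killed by some non-zero $\xi$. For a fixed $\xi$ this confines $z$ to an affine subspace of codimension at least $r$. So these $z$ have density at most $p^{s-r}$. The same argument, using \eqref{affine}, shows that the $z$ for which $\partial_z$ is not surjective modulo $p$ have density at most $p^{s-r}$.

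We have $p^{-r/2}+2p^{s-r}=p^{-s}(p^{-1}+2p^{-2})<p^{-s}$. Hence $\bar o$ has a zero $\bar z$ outside both exceptional sets. Write $O_2$ as a quotient of a free $\Zp$-module of rank $\dim O_2/p$, and lift the coefficients of $o$ to this module. By Hensel's lemma $\bar z$ lifts to $z\in\Zp^m$ with $o(z)=0$. The map $\partial_z$ is surjective by Nakayama's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Let $z$ be as in Proposition \ref{good_z} and let $\Gamma$ act on $H/N_2$-modules via $z\phi_1$. For $n\ge 2$ the group $B_n=N_n/N_{n+2}$ is abelian. It is a finitely generated $\Omega/I^2$-module, and $IB_n=A_{n+1}$. We claim that
\begin{equation}\label{inj}
H^2_T(B_n)\rightarrow H^2_T(A_n)
\end{equation}
is injective. A surjection $(\Omega/I^2)^j\rightarrow B_n$ maps $(I/I^2)^j$ onto $A_{n+1}$, so $H^2_T(I/I^2)^j$ surjects onto $H^2_T(A_{n+1})$. The map $H^2_T(I/I^2)\rightarrow H^2_T(\Omega/I^2)$ is zero, since $\partial_z$ is surjective. Therefore $H^2_T(A_{n+1})\rightarrow H^2_T(B_n)$ is zero, which proves the claim.

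As $o(z)=0$, there is a solution $\psi_2$ modulo $N_3$ which lifts $z\phi_1$. Suppose that $n\ge 2$ and that $\psi_n$ is a solution modulo $N_{n+1}$ which lifts $z\phi_1$. Consider the reduction of $\psi_n$ modulo $N_n$. The obstruction to lifting it modulo $N_{n+2}$ lies in the kernel of \eqref{inj}, so it vanishes. We obtain a solution $\psi_{n+1}$ modulo $N_{n+2}$ which is congruent to $\psi_n$ modulo $N_n$. Since $\bigcap_nN_n=1$, the inverse limit of the solutions $\psi_n\bmod N_n$ is a solution with values in $H$.
\end{proof}

\section{Auxiliary primes}\label{sec_aux}
Let $F$ be totally imaginary, let $E/F$ be a finite Galois extension unramified outside $p$, and let $\emptyset\neq\Sigma\subsetneq S$. In this section we assume that
\begin{equation}\label{star}
\mu_p\not\subset E_u\quad\text{for every place $u$ of $E$ above $S\setminus\Sigma$.}
\end{equation}
In particular, $\mu_p\not\subset E$. The condition persists if we replace $F$ by a cyclic extension of degree $p$. Let $\Gamma'=\Gamma_{E(\mu_p)}$. If $V$ is a finite $\Fp[\Gal(E/F)]$-module and $Q$ is a finite set of finite places disjoint from $S$ then we let
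$$Z_Q(F,V)=H^1_{S\setminus\Sigma}(F,S\cup Q,V^D),\qquad Z(F,V)=Z_\emptyset(F,V).$$
By Proposition \ref{PT} the group $Z_Q(F,V)$ is dual to $H^2_{\Sigma\cup Q}(F,S\cup Q,V)$.

\begin{lem}\label{injective}
The maps $Z_Q(F,V)\rightarrow H^1(\Gamma_F,V^D)\rightarrow\Hom(\Gamma',V^D)$ are injective. Thus $Z_Q(F,V)$ is the group of classes which are unramified outside $S\cup Q$ and trivial at $S\setminus\Sigma$.
\end{lem}
\begin{proof}
By \eqref{star} we have $H^0(F_u,V^D)=0$ for $u\in S\setminus\Sigma$, so the first map is injective. The normal subgroup $\Gal(E(\mu_p)/E)$ of $\Gal(E(\mu_p)/F)$ has order prime to $p$ and has no invariants on $V^D$. Hence $H^1(\Gal(E(\mu_p)/F),V^D)=0$, and the second map is injective.
\end{proof}

\subsection{Prescribing a triple product}
Let $V_1,\ldots,V_s$ be pairwise non-isomorphic simple $\Fp[\Gal(E/F)]$-modules, let $k_i=\End(V_i)$ be their fields of equivariant endomorphisms, and let $Z_i=Z(F,V_i)$. Let $X_i\subset H^1_\Sigma(F,V_i)$ be $k_i$-subspaces which inject into $\Hom(\Gamma_E,V_i)$.

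\begin{prop}\label{key}
Suppose that we are given linear forms $\beta_i:Z_i\otimes_{k_i}X_i\rightarrow\Fp$, characters $y_u:\Gamma_u\rightarrow\Fp$ for $u\in S$, and an element $\theta\in\Gamma_E$ with $x(\theta)=0$ for all $i$ and all $x\in X_i$. Then there are infinitely many primes $q$ of $F$, of degree one over $\QQ$ and split completely in $E(\mu_p)$, for which there are a decomposition group $\Gamma_q$ and a character $y:\Gamma_{F,S\cup\{q\}}\rightarrow\Fp$ such that:
\begin{enumerate}
\item $y$ is ramified at $q$, and $y|_{\Gamma_u}=y_u$ for all $u\in S$;
\item $\Frob_q$ and $\theta$ have the same image in $\Gamma_{E,S}^{\ab}/p$;
\item every $x\in X_i$ has a lift $\tilde x\in H^1_{\Sigma\cup\{q\}}(F,S\cup\{q\},V_i)$ such that
$$\langle\chi,\tilde x\cup y\rangle=\beta_i(\chi\otimes x),\quad\forall\chi\in Z_i.$$
\end{enumerate}
\end{prop}
\begin{proof}
We represent the elements of $Z_i$ and $X_i$ by relative cocycles $(\chi,(m_u))$ and $(x,(a_u))$ in a $k_i$-linear way. Let
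$$\Theta=\prod_i\Hom(Z_i\otimes_{k_i}X_i,\mu_p).$$
This Galois module is a direct sum of copies of $\mu_p$. The products $\chi\cup x$ define a $2$-cocycle $\kappa$ with values in $\Theta$. For $u\in S$ we have $\kappa|_{\Gamma_u}=d\nu_u$, where $\nu_u$ is given by $-\chi\cup a_u$ if $u\in\Sigma$ and by $m_u\cup x$ otherwise. At the other finite places $\kappa$ is unramified, so it is again a coboundary. The Brauer--Hasse--Noether theorem gives $\nu\in C^1(\Gamma_F,\Theta)$ with $d\nu=\kappa$. We fix a finite set $R\supset S$ such that $\nu$ factors through $\Gamma_{F,R}$.

We claim that $\nu$ takes every value in $\Theta$ on each coset of $[\Gamma',\Gamma']$ in $\Gamma'$. First observe that the evaluation map
\begin{equation}\label{eval}
\Gamma'\rightarrow\prod_i\Hom_{k_i}(Z_i,V_i^D)\times\prod_i\Hom_{k_i}(X_i,V_i)
\end{equation}
is surjective. Indeed, its image is a Galois submodule, and the simple modules $V_i^D$ and $V_j$ are pairwise non-isomorphic, as $\mu_p\not\subset E$. If the image were proper then a non-zero element of some $Z_i$ or $X_i$ would vanish on $\Gamma'$. This is excluded by Lemma \ref{injective} and by the assumption on $X_i$, since $[\Gamma_E:\Gamma']$ is prime to $p$.

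On $\Gamma'$ the cocycle $\kappa$ is biadditive and $\nu(gh)=\nu(g)+\nu(h)-\kappa(g,h)$. Hence $\nu(\gamma g)=\nu(\gamma)+\nu(g)$ for $\gamma\in[\Gamma',\Gamma']$, and
$$\nu([g,h])=\kappa(h,g)-\kappa(g,h).$$
Let $\lambda$ and $\lambda'$ be $k_i$-linear forms on $Z_i$ and $X_i$, let $f\in V_i^D$ and let $w\in V_i$. By \eqref{eval} we may choose $h$ whose only non-zero component is $\chi\mapsto\lambda(\chi)f$, and $g$ whose only non-zero component is $x\mapsto\lambda'(x)w$. Then $\nu([g,h])$ is the map $\chi\otimes x\mapsto f(\lambda(\chi)\lambda'(x)w)$. Such maps span $\Theta$, and the claim follows.

Fix an isomorphism $\iota:\mu_p\rightarrow\Fp$ of groups. The map
$$\Gamma'\rightarrow\Hom(H^1(\Gamma_{F,R},\mu_p),\mu_p)\times\Gamma_{E,S}^{\ab}/p$$
is surjective onto each factor, by Lemma \ref{injective} and because $[\Gamma_E:\Gamma']$ is prime to $p$. The group $\Gamma_E$ acts on the first factor by a non-trivial character and on the second trivially, so the map is surjective. Hence there is $\sigma\in\Gamma'$ which has the same image as $\theta$ in $\Gamma_{E,S}^{\ab}/p$ and satisfies
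\begin{equation}\label{recip}
\iota(a(\sigma))+\sum_{u\in S}\inv_u(a\cup y_u)=0,\quad\forall a\in H^1(\Gamma_{F,R},\mu_p).
\end{equation}
These conditions depend only on $\sigma$ modulo $[\Gamma',\Gamma']$. By the claim we may also arrange that
\begin{equation}\label{target}
\sum_{u\in S}\inv_u\bigl((\nu_u-\nu)\cup y_u\bigr)-\iota(\nu(\sigma))=(\beta_i)_i
\end{equation}
in $\prod_i\Hom(Z_i\otimes_{k_i}X_i,\Fp)$. The Chebotarev density theorem gives infinitely many primes $q\notin R$ of degree one for which a Frobenius element $\sigma=\Frob_q$ lies in $\Gamma'$ and has all these properties. In particular, (2) holds.

By local duality there is a ramified character $y_q$ of $\Gamma_q$, unique up to an unramified one, such that $\inv_q(a\cup y_q)=\iota(a(\sigma))$ for all unramified $a\in H^1(F_q,\mu_p)$. Put $y_u=0$ for $u\in R\setminus S$. By the Poitou--Tate sequence the image of $H^1(\Gamma_{F,R\cup\{q\}},\Fp)$ in
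$$\bigoplus_{u\in R}H^1(F_u,\Fp)\oplus H^1(F_q,\Fp)/H^1_{\mathrm{ur}}(F_q,\Fp)$$
is the annihilator of $H^1(\Gamma_{F,R},\mu_p)$; this is a form of the Gras--Munnier criterion \cite{GM}. So \eqref{recip} gives a character $y$ with these local components. It is unramified outside $S\cup\{q\}$ and satisfies (1).

Every $x\in X_i$ vanishes on $\Gamma_q$ by (2). We define $\tilde x$ by setting $a_q=0$, and we compute $\langle\chi,\tilde x\cup y\rangle$ from \eqref{formula} with $\eta=\nu\cup y$ evaluated at $\chi\otimes x$. For $u\in S$ we have $\eta_u=\nu_u\cup y_u$. At $q$ we have $\eta_q=0$ and $\nu|_{\Gamma_q}$ is an unramified cocycle, so the contribution is $-\iota(\nu(\sigma))$. The places in $R\setminus S$ do not contribute, because $y$ vanishes there. At all other places $\eta$ is unramified. Thus (3) follows from \eqref{target}.
\end{proof}

\subsection{Cyclic extensions}
Let $y:\Gamma_{F,S\cup Q}\rightarrow\Fp$ be a non-zero character, let $F'$ be the field cut out by $y$ and let $C=\Gal(F'/F)$. We abbreviate $H^i_{\Sigma\cup Q}(F,S\cup Q,-)$ to $\mathcal H^i$.

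\begin{lem}\label{cyclic}
Let $h=\dim Z_Q(F,V)$, and let $h'$ be the dimension of the cokernel of $\cup\, y:\mathcal H^1(V)\rightarrow\mathcal H^2(V)$. Then:
\begin{enumerate}
\item $\dim Z(F',V)\le h+(p-1)h'\le ph$;
\item the cokernel of $\cores:H^1_{\Sigma\cup Q}(F',S\cup Q,V)\rightarrow\mathcal H^1(V)$ has dimension at most $(p-1)h$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\Fp[C]=\Fp[\varepsilon]/(\varepsilon^p)$ and let $Y=\mathcal H^2(V\otimes\Fp[C])$. By Shapiro's lemma $Y$ is dual to $Z_Q(F',V)$, which contains $Z(F',V)$. Since $\mathcal H^2$ is right exact, we have $Y/\varepsilon^jY=\mathcal H^2(V\otimes\Fp[\varepsilon]/(\varepsilon^j))$. So $\dim Y/\varepsilon Y=h$. The connecting homomorphism of $0\rightarrow V\rightarrow V\otimes\Fp[\varepsilon]/(\varepsilon^2)\rightarrow V\rightarrow 0$ is a non-zero multiple of $\cup\, y$, so $\dim\varepsilon Y/\varepsilon^2Y=h'$. For $j\ge 1$ the space $\varepsilon^jY/\varepsilon^{j+1}Y$ is a quotient of $\varepsilon Y/\varepsilon^2Y$, and (1) follows. The cokernel in (2) embeds into $\mathcal H^2(V\otimes\varepsilon\Fp[C])$, and $V\otimes\varepsilon\Fp[C]$ is a successive extension of $p-1$ copies of $V$.
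\end{proof}

\section{Construction of the number field}\label{sec_field}
In this section we construct a field to which Theorem \ref{criterion} applies. We will use the following consequence of Krasner's lemma and weak approximation several times: given separable monic polynomials of the same degree over finitely many completions of a number field, there is a global polynomial which defines the same \'etale algebras at these places.

\subsection{The abelian step}

\begin{prop}\label{abelian}
There exist a totally imaginary number field $F$, dense in $K$, a homomorphism $\phi_1:\Gamma_{F,S}\rightarrow H/N_2$ and a set $\Sigma\subset S$ containing $v$ such that:
\begin{enumerate}
\item $\phi_1|_{\Gamma_K}$ is the reduction of $\rho$ modulo $N_2$;
\item $\sum_{u\in\Sigma}[F_u:\Qp]\le\frac18[F:\QQ]$ and $|\Delta|\le\frac14[F:\QQ]$;
\item the field $E$ cut out by $\Gamma_{F,S}\rightarrow\Delta$ satisfies \eqref{star}.
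\end{enumerate}
\end{prop}
\begin{proof}
Let $m\ge\max(7[K:\Qp],4|\Delta|)$. Choose a totally real field $k_0$, dense in $K$, with $k_0\otimes\Qp\cong K\times\Qp^m$. Let $M^+$ be the splitting field of a polynomial over $k_0$ which defines $L$ at $v$, and which splits into linear factors at the real places and at the other places above $p$. Let $M$ be the compositum of $M^+$ with an imaginary quadratic field in which $p$ splits. Then $M$ is a CM field, Galois over $k_0$ and dense in $L$. Complex conjugation $c$ does not fix the place $v$ of $M$. Every place $w$ of $M$ above $p$ which does not lie above the place $v$ of $k_0$ has $M_w=\Qp$. We fix one such $w$ and note that $\mu_p\not\subset M$.

Let $\widetilde M$ be the maximal abelian pro-$p$ extension of $M$ unramified outside $p$, and let $Y=\Gal(\widetilde M/M)$. This is a finitely generated $\Zp$-module. Class field theory gives an exact sequence
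$$U:=\OO_M[1/p]^\times\otimes\Zp\rightarrow\prod_{u\mid p}\widehat{M_u^\times}\rightarrow Y,$$
where the hat denotes the pro-$p$ completion. We claim that $\widehat{M_v^\times}\rightarrow Y$ is injective. Let $\xi\in U$ have trivial image at every $u\neq v$, and let $\eta=\xi/c(\xi)$. Then $\eta$ has the same image as $\xi$ at $v$, and it has trivial image at every $u\neq v,cv$. It lies in the minus part of $U$. The valuations are jointly injective on this minus part, since the minus part of $\OO_M^\times\otimes\Zp$ is $\mu_{p^\infty}(M)=1$. Let $\pi$ generate the $j$-th power of the prime ideal $v$, for some $j\ge 1$, and let $\alpha=\pi/c(\pi)$. Then $\eta^j=\alpha^{\ord_v(\eta)}$. As $\alpha$ is not a root of unity, its image in $\widehat{M_w^\times}\cong\Zp^2$ is non-trivial. Hence $\ord_v(\eta)=0$ and $\eta=1$, which proves the claim.

Let $k_1=M\cap K$. This field is totally imaginary and $\Gal(M/k_1)=\Delta$. Let $D$ be the image of $\Gamma_K$ in $\Gal(\widetilde M/k_1)$. By the claim $D$ is the Galois group over $K$ of the maximal abelian pro-$p$ extension of $L$. So $\rho\bmod N_2$ factors through $D$. Choose a $\Delta$-stable complement to $(D\cap Y)[1/p]$ in $Y[1/p]$, and let $B$ be its intersection with $p^iY$, where $i$ is so large that $p^iY$ is torsion-free. Then $B$ is normal in $\Gal(\widetilde M/k_1)$, the intersection $B\cap D$ is trivial, and $BD$ is open. Let $k_2\subset K$ be the fixed field of $BD$, and let $\phi_1$ be the composition
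$$\Gamma_{k_2}\rightarrow BD\rightarrow D\rightarrow H/N_2.$$
It extends $\rho\bmod N_2$. Its reduction modulo $N$ cuts out $k_2M$, which is an abelian $p$-extension of $M$. The restriction of $\phi_1$ to $\Gamma_{k_2M}$ is unramified outside $p$.

Finally, let $F$ be the splitting field of a polynomial over $k_2$ which splits into linear factors at the places above $p$, and which defines the same algebra as $k_2M$ at each of the other places that ramify in $k_2M/k_2$. Then $F\subset K$ and $\phi_1|_{\Gamma_F}$ is unramified outside $p$. Let $\Sigma$ be the set of places of $F$ above the place $v$ of $k_0$. Part (2) holds by the choice of $m$. The completions of $E=FM$ above $S\setminus\Sigma$ have $p$-power degree over $\Qp$, which gives (3).
\end{proof}

We fix such data and write $F_0$ for the field $F$. If $F$ is a finite extension of $F_0$ then we denote by $T$ the set of its places above the place $v$ of $F_0$. The constants implied by $O(\cdot)$ below depend only on the fixed data. Part (2) of Proposition \ref{abelian} holds for every such $F$, so Proposition \ref{PT} gives
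\begin{equation}\label{euler}
\dim H^1_\Sigma(F,M)-\dim H^2_\Sigma(F,M)=e(F)\dim M,\qquad e(F)\ge\tfrac38[F:\QQ],
\end{equation}
for all finite $\Lambda$-modules $M$, where $e(F)$ is an integer.

\subsection{A tower with small obstruction groups}

\begin{prop}\label{tower}
There is a tower $F_0\subset F_1\subset\cdots$ of cyclic extensions of degree $p$, in which the places in $T$ split completely and the places in $\Sigma\setminus T$ are inert, such that
$$\dim H^2_\Sigma(F_n,M)=O(n)\cdot\dim M$$
for all $n\ge 1$ and all finite $\Lambda$-modules $M$.
\end{prop}
\begin{proof}
Suppose that $F=F_n$ has been constructed. As $F\subset K$, the map $\Gamma_{F,S}\rightarrow\Delta$ is surjective. It cuts out a field $E$ which satisfies \eqref{star}. Let $V_1,\ldots,V_s$ be the simple $\Lambda$-modules. The kernel of $H^1_\Sigma(F,V_i)\rightarrow\Hom(\Gamma_E,V_i)$ has dimension at most
$$|\Sigma|\dim V_i+\dim H^1(\Delta,V_i)\le(|\Sigma|+|\Delta|)\dim V_i\le\tfrac38[F:\QQ]\dim V_i.$$
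By \eqref{euler} we can therefore choose the subspaces $X_i$ in Proposition \ref{key} with $\dim X_i=\dim Z_i$. Let $\beta_i$ be the trace of a perfect $k_i$-bilinear pairing and let $\theta=1$. Let $y_u$ be a non-zero unramified character for $u\in\Sigma\setminus T$, and zero for the other $u\in S$. We obtain $q$ and $y$, and we let $F_{n+1}$ be the field cut out by $y$.

The quotient of $H^1(F_q,V_i^D)$ by its unramified subspace has dimension $\dim V_i$. Hence $\dim Z_{\{q\}}(F,V_i)\le\dim Z_i+\dim V_i$. Part (3) of Proposition \ref{key} shows that the image of $\cup\, y$ has dimension at least $\dim Z_i$. So its cokernel has dimension at most $\dim V_i$, and Lemma \ref{cyclic} gives
$$\dim Z(F_{n+1},V_i)\le\dim Z(F_n,V_i)+p\dim V_i.$$
This proves the bound for simple modules, and the general case follows by d\'evissage.
\end{proof}

\subsection{Cup products of large rank}

\begin{prop}\label{large_rank}
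Let $n$ be sufficiently large and let $h=\dim H^2_\Sigma(F_n,\Lambda)$. There is a cyclic extension $F'/F_n$ of degree $p$, in which all places above $p$ split completely, such that
$$\dim H^2_\Sigma(F',\Lambda)\le ph,\qquad\rk_\Sigma(F')\ge n^2/p-h.$$
\end{prop}
\begin{proof}
Write $F=F_n$, let $E$ be the field cut out by $\Gamma_{F,S}\rightarrow\Delta$, and let $k=n^2$. Let $Z=Z(E,\Fp)$ and $\Xi=\prod_{\delta\in\Delta}Z$. By Shapiro's lemma $\dim Z=h=O(n)$.

We first choose the primes which ramify in $F'$. Let $\mathcal X$ be the group of characters $\Gamma_{E,S}\rightarrow\Fp$ that are trivial at the places above $\Sigma$. By Lemma \ref{free2}, \eqref{euler} and Proposition \ref{tower}, the $\Lambda$-module $H^1_\Sigma(F,\Lambda)=H^1_\Sigma(E,\Fp)$ contains a free module of rank at least $\frac38[F:\QQ]-O(n)$. It surjects onto $\mathcal X$, and the dimension of the kernel is at most the number of places of $E$ above $\Sigma$. This number is $|T|+O(1)\le\frac18[F:\QQ]+O(1)$, because the decomposition group of every place in $T$ surjects onto $\Delta$ and $|\Sigma\setminus T|$ does not depend on $n$. So by Lemma \ref{free1} the module $\mathcal X$ contains a free module of rank at least $\frac14p^n-O(n)$. For large $n$ this exceeds $k(\dim\Xi+1)=O(n^3)$. Thus we have
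$$\mathcal X\supset X\oplus X',\qquad X=\bigoplus_{\delta\in\Delta}\delta X_0,$$
where $X'$ is free with basis $e_1,\ldots,e_k$, and $X_0$ is a vector space which we identify with $(\Xi^*)^k$. We write the elements of $X_0$ as $x=(x_1,\ldots,x_k)$.

For $1\le j\le k$ choose $\theta_j\in\Gamma_E$ such that $e_j(\theta_j)=1$, while all elements of $X$ and all $\delta e_i$ with $(\delta,i)\neq(1,j)$ vanish at $\theta_j$. Let $\beta_j:Z\otimes X\rightarrow\Fp$ be the unique linear form such that
$$\sum_\delta\beta_j(\chi_\delta\otimes\delta x)=x_j(\xi),\quad\forall\xi=(\chi_\delta)_\delta\in\Xi,\quad\forall x\in X_0.$$
We apply Proposition \ref{key} to the trivial extension $E/E$, the module $\Fp$, a linear lift of $X$ to $H^1_\Sigma(E,\Fp)$, and the data $\beta_j$, $y_u=0$ and $\theta_j$. We obtain primes $\mathfrak q_1,\ldots,\mathfrak q_k$ of $E$, which we may assume to be unramified over $\QQ$ and of distinct residue characteristics, and characters $y_j$ of $\Gamma_E$. The character $y_j$ is trivial at all places above $p$ and is ramified exactly at $\mathfrak q_j$. Let $Q$ be the set of primes of $F$ below the $\mathfrak q_j$. They split completely in $E$. By the choice of the $\theta_j$, the elements of $X$ are trivial at all places above $Q$, and evaluation at the Frobenius elements at these places is a bijection from $X'$ onto $\Fp^{k|\Delta|}$.

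We have
\begin{equation}\label{nogrowth}
Z_Q(E,\Fp)=Z.
\end{equation}
Indeed, if $\chi\in Z_Q(E,\Fp)\subset E^\times/p$ and $x\in X'$ then the reciprocity law for $\chi\cup x$ reads $\sum_{\mathfrak q}\ord_{\mathfrak q}(\chi)\,x(\Frob_{\mathfrak q})=0$, where $\mathfrak q$ runs over the places above $Q$. So $\chi$ is unramified at all of them.

If $\chi\in Z$ then $\inv_u(\chi\cup y_j)=0$ for every $u\neq\mathfrak q_j$, and hence also for $u=\mathfrak q_j$. It follows from \eqref{formula} that, for $\tilde x=(x,(a_u))$ in $H^1_{\Sigma\cup Q}(E,S\cup Q,\Fp)$, the value $\langle\chi,\tilde x\cup y_j\rangle$ does not depend on the $a_u$. The same formula shows that it can be computed with $\{\mathfrak q_j\}$ in place of $Q$, since $\chi\cup a_u\cup y_j$ is unramified at the other places $u$ above $Q$. Thus if $\tilde x$ is any lift of $x\in X_0$ then
\begin{equation}\label{down}
\sum_\delta\langle\chi_\delta,\delta\tilde x\cup y_j\rangle=x_j(\xi),\quad\forall\xi=(\chi_\delta)_\delta\in\Xi.
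\end{equation}

The character $\sum_j\cores_{E/F}(y_j)$ of $\Gamma_F$ is trivial at the places above $p$ and is ramified exactly at $Q$. Let $F'$ be the field it cuts out, let $C=\Gal(F'/F)$ and let $E'=EF'$, so that $\Gal(E'/F)=\Delta\times C$. Let $Z'=Z(E',\Fp)$. By \eqref{nogrowth} and Lemma \ref{cyclic} we have $\dim Z'\le ph$, which is the first assertion. Since $\mu_p\not\subset E'$, a $C$-invariant element of $Z'$ descends to $H^1(\Gamma_{E,S\cup Q},\mu_p)$. It descends to $Z_Q(E,\Fp)$, because the places above $p$ split in $E'$. Hence
\begin{equation}\label{invariants}
(Z')^C=\res(Z).
\end{equation}

It remains to bound the rank. Identify $\Lambda$ with the algebra of functions on $\Delta$. The map $f\otimes f'\mapsto((\delta f)f')_\delta$, where $\delta$ acts by right translation, is an isomorphism $\Lambda\otimes\Lambda\cong\prod_\delta\Lambda$ of left modules. So by Shapiro's lemma and duality the forms in the definition of $\rk_\Sigma(F')$ are
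$$B_\xi(x',y')=\sum_\delta\langle\chi_\delta,\delta x'\cup y'\rangle,\qquad x',y'\in H^1_\Sigma(E',\Fp),$$
where $\xi=(\chi_\delta)_\delta$ runs over the non-zero elements of $\prod_\delta Z'$.

Assume first that $\xi$ is $C$-invariant. By \eqref{invariants} we may regard it as an element of $\Xi$. Since $E'/E$ is tamely ramified of degree $p$ at $\mathfrak q_j$, the character $\res(y_j)$ of $\Gamma_{E'}$ is unramified. It is trivial above $p$, so it lifts to a class $y'_j\in H^1_\Sigma(E',\Fp)$. Let $X_1$ be the subspace of those $x\in X_0$ which have a lift of the form $\cores(\tilde x')$ with $\tilde x'\in H^1_{\Sigma\cup Q}(E',S\cup Q,\Fp)$. By \eqref{nogrowth} and Lemma \ref{cyclic} its codimension is at most $(p-1)h$. The character underlying $\tilde x'$ is trivial above $Q$, so by forgetting the components at $Q$ we obtain a class $x'\in H^1_\Sigma(E',\Fp)$. Formula \eqref{formula}, the projection formula and \eqref{down} give
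$$B_\xi(x',y'_j)=\sum_\delta\langle\res(\chi_\delta),\delta\tilde x'\cup\res(y_j)\rangle=\sum_\delta\langle\chi_\delta,\delta\cores(\tilde x')\cup y_j\rangle=x_j(\xi).$$
As $\xi\neq 0$, the map $X_0\rightarrow\Fp^k$, $x\mapsto(x_j(\xi))_j$ is surjective. Hence $B_\xi$ has rank at least $k-(p-1)h$.

Now let $\xi\neq0$ be arbitrary and let $\tau$ generate $C$. For some $i$ with $0\le i\le p-1$ the element $\xi'=(\tau-1)^i\xi$ is non-zero and $C$-invariant. The form $B_{\xi'}$ is a linear combination of the $p$ forms $B_{\tau^a\xi}$, each of which has the same rank as $B_\xi$. So $B_\xi$ has rank at least $(k-(p-1)h)/p\ge n^2/p-h$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
There exist a number field $F$, dense in $K$, and a continuous homomorphism $\phi:\Gamma_{F,S}\rightarrow H$ whose restriction to $\Gamma_K$ is $\rho$.
\end{thm}
\begin{proof}
Let $n$ be large and let $F$ be the field $F'$ of Proposition \ref{large_rank}. The place $v$ of $F_0$ splits completely in $F$, so $F$ is a dense subfield of $K$. For every $u\in T$ there is $\gamma\in\Gamma_{F_0}$ with $\Gamma_u=\gamma\Gamma_K\gamma^{-1}$. We choose $h_u\in H$ lifting $\phi_1(\gamma)$ and put $\rho_u(\gamma g\gamma^{-1})=h_u\rho(g)h_u^{-1}$. This is a lift of $\phi_1|_{\Gamma_u}$, and we may take $\rho_v=\rho$.

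The set $\Sigma\setminus T$ consists of $O(1)$ places of $F$, each of degree at least $p^n$. So Propositions \ref{tower} and \ref{large_rank} and Lemma \ref{shrink} give
$$\dim H^2_T(F,\Lambda)=O(n),\qquad\rk_T(F)\ge\min(n^2/p,p^n)-O(n).$$
Thus the hypothesis of Theorem \ref{criterion} holds for large $n$. A conjugate of the resulting homomorphism $\phi$ restricts to $\rho$ on $\Gamma_K$.
\end{proof}

Theorem \ref{intro_main} follows by replacing $H$ with the image of $\rho$.

\begin{remar}\label{two}
The assumption that $p$ is odd enters mainly through \eqref{star}, which cannot hold if $p=2$. This condition makes the classes with coefficients in $V$ independent of those with coefficients in $V^D$, and this independence is used twice in the proof of Proposition \ref{key}. We have not proved the theorem for $p=2$.
\end{remar}

\section{Application to local representations and their deformations}\label{sec_app}
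A compact $p$-adic Lie group has an open pro-$p$ subgroup, so the following is a special case of Theorem \ref{main}.

\begin{cor}\label{lie}
Let $K_\infty/K$ be a $p$-adic Lie extension. There exist a number field $F$, dense in $K$, and a Galois extension $F_\infty/F$ unramified outside $p$, such that $F_\infty K=K_\infty$ and $\Gal(K_\infty/K)\rightarrow\Gal(F_\infty/F)$ is an isomorphism.
\end{cor}

If $E$ is a number field then we denote by $E_S(p)$ its maximal pro-$p$ extension unramified outside $p$.

\begin{cor}\label{retract}
Let $L/K$ be a finite Galois extension. There is a Galois extension $E/F$ of number fields, unramified outside $p$, with completion $L/K$ at $v$ and with the same Galois group, such that the natural map
$$\Gal(L(p)/K)\rightarrow\Gal(E_S(p)/F)$$
has a continuous left inverse.
\end{cor}
\begin{proof}
Apply Theorem \ref{main} to $H=\Gal(L(p)/K)$ and $N=\Gal(L(p)/L)$, and let $E$ be the fixed field of $\phi^{-1}(N)$. Then $\phi$ factors through $\Gal(E_S(p)/F)$ and is the required left inverse.
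\end{proof}

Composition with this left inverse is an exact, fully faithful tensor functor from the representations of $\Gamma_K$ on which $\Gamma_L$ acts through a pro-$p$ group, over any ring of coefficients, to the representations of $\Gamma_{F,S}$. It is a section of the functor of restriction to $\Gamma_K$.

\begin{cor}\label{defrings}
Let $\OO$ be the ring of integers of a finite extension of $\Qp$ with residue field $k$, let $G$ be an affine group scheme of finite type over $\OO$, and let $\rhobar:\Gamma_K\rightarrow G(k)$ be a continuous representation. There exist a number field $F$, dense in $K$, and an extension $\bar r:\Gamma_{F,S}\rightarrow G(k)$ of $\rhobar$ such that the map $R^\square_{\rhobar}\rightarrow R^\square_{\bar r}$ between the universal framed deformation rings has a left inverse in the category of local $\OO$-algebras.
\end{cor}
\begin{proof}
Let $L$ be the field cut out by $\rhobar$. If $A$ is a complete local noetherian $\OO$-algebra with residue field $k$ then the kernel of $G(A)\rightarrow G(k)$ is pro-$p$. So every lift of $\rhobar$ to $A$ factors through $\Gal(L(p)/K)$. Let $\phi$ be as in the proof of Corollary \ref{retract} and let $\bar r=\rhobar\circ\phi$. Composition with $\phi$ is a natural transformation from the lifts of $\rhobar$ to the lifts of $\bar r$, and it is a section of the restriction map. The assertion follows from Yoneda's lemma.
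\end{proof}

\end{document}
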